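\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\VA}{\mathsf{VA}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tA}{\tilde{A}}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cone}{Cone}

\newlist{thmlist}{enumerate}{1}
\setlist[thmlist]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Semilinearity over Surface Groups and Graph Products]{Semilinearity of Valence Automata over Surface Groups and Graph Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
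Call a monoid semilinear if valence automata over it accept only languages with
semilinear Parikh image. Buckheister and Zetzsche determined which graph
products of copies of the bicyclic monoid and the integers are semilinear. We
admit finite groups as further factors.

First, we prove that the fundamental groups of closed hyperbolic surfaces are
semilinear, and with them the right-angled Coxeter groups of cycles. Second, we
characterize the semilinear graph products of bicyclic monoids, infinite cyclic
groups, and finite groups, under a hypothesis that concerns only induced cycles
passing through small finite groups. Third, we deduce that surface groups have
decidable rational subset and submonoid membership problems.
\end{abstract}

\maketitle

\section{Introduction}
A valence automaton over a monoid $M$ is a finite automaton that multiplies a
register by an element of $M$ at each step, and accepts only if the register
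ends at the identity. Stacks and several kinds of counters arise from suitable
choices of $M$. We call $M$ \emph{semilinear} if Parikh's
theorem~\cite{Parikh} holds for this model, that is, if all accepted languages
have semilinear Parikh images.

Lohrey and Steinberg~\cite{LS} used this property to decide rational subset
membership in graph groups. Buckheister and Zetzsche~\cite{BZ} characterized the
semilinear graph products of copies of the bicyclic monoid $\B$ and of $\Z$.
Their characterization of context-freeness allows finite factors, but the one of
semilinearity does not. Finite factors change the problem. Over $\B$ and $\Z$, an
induced cycle of length at least four always destroys semilinearity, whereas a
longer cycle of groups of order two gives a group that is virtually the
fundamental group of a closed hyperbolic surface. Gilman, Kropholler, and
Schleimer~\cite{GKS} proved that fundamental groups of finite volume hyperbolic
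three-manifolds are not semilinear. They concluded that the word problems of
these groups are not multiple context-free, and left that question open for
surfaces.

We prove three results. First, every surface group is semilinear
(Theorem~\ref{thm:surface}). In particular, the method of \cite{GKS} cannot
settle their question. We show that every computation can be replaced, up to
its Parikh image and some loops from a fixed finite list, by one that does not
run around a large hyperbolic disc.

Second, we extend the characterization in \cite{BZ} to graph products of copies
of $\B$, copies of $\Z$, and finite groups (Theorem~\ref{thm:main}). The theorem
has a hypothesis on induced cycles. It holds for all products considered in
\cite{BZ}, for all chordal graphs, whenever the finite groups have at least as
many elements as the graph has vertices, and for cycles of groups of order two.
We have not been able to remove this hypothesis. For example, we do not know
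whether the pentagon of groups of order three is semilinear.

Third, we obtain an analogue of Benois' theorem~\cite{Benois} for surface groups:
the geodesic words representing the elements of a rational subset form a regular
language. It follows that rational subset membership, and hence submonoid
membership, is decidable (Corollary~\ref{cor:rational}). To our knowledge,
submonoid membership was previously known to be decidable only for special
classes of submonoids, by work of Foniqi and Gray~\cite{FG} and of
Asencio-Mart\'in, Britnell, Duncan, Francoeur, and Rees~\cite{ABDFR}.

Two ideas in the proof have precedents. The half-plane in the proof of
Lemma~\ref{lem:winding} is a version for automata of a result of Jacques and
Short~\cite{JS} on limit sets of finitely generated semigroups of M\"obius
transformations. Lemma~\ref{lem:horo} applies the principle that maximal entropy
forces horocyclic invariance~\cite{MT}, by way of entropy averages over dyadic
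scales as in \cite{HS}. We prove both lemmas directly.

\section{Basic notions}
A \emph{valence automaton} over a monoid $M$ has a finite set $Q$ of states, an
initial state $q_0$, final states, and a finite set $E$ of edges $(p,w,m,q)$,
where $p,q\in Q$, $w$ is a word, and $m\in M$. It accepts the words read along
those walks from $q_0$ to a final state whose monoid labels multiply to $1$. The
class of languages so obtained is $\VA(M)$. We write $\Psi$ for the Parikh map. A
subset of $\N^k$ is \emph{semilinear} if it is a finite union of translates of
finitely generated submonoids. The monoid $M$ is \emph{semilinear} if $\Psi(L)$
is semilinear for all $L\in\VA(M)$. This property passes to submonoids.

The bicyclic monoid is $\B=\langle x,\bar x\mid x\bar x=1\rangle$, and $F_2$ is
the free group of rank two. Let $\Gamma$ be a finite simple graph on $V$ in which
each vertex $v$ \emph{carries} a monoid $M_v$. The \emph{graph product} is the
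free product of the $M_v$ modulo the relations that make monoids on adjacent
vertices commute. For $U\subseteq V$, the graph product $M_U$ over the subgraph
induced by $U$ is a submonoid. We write $N(v)$ for the set of neighbors of $v$
and put $N[v]=N(v)\cup\{v\}$. A \emph{hole} is an induced cycle of length at
least four. A graph without holes is \emph{chordal}.

Let $\HH$ be the upper half-plane with its hyperbolic metric $d$, let $B(z,r)$
be the open disc, and let $\GG=\mathrm{PSL}_2(\R)$. A \emph{surface group} is a
discrete, cocompact, torsion-free subgroup of $\GG$. The angle that a curve
\emph{sweeps} around $z$ is the total change of its direction as seen from $z$,
counted counterclockwise. We use the following standard facts, in which $c_0$ and
$\delta$ are absolute constants.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $a$ and $b$ subtend an angle $\theta\in(0,\pi]$ at $z$, then
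$\cosh d(z,[a,b])\le 1/\sin(\theta/2)$. In particular,
$d(z,[a,b])\le\log(2\pi/\theta)$.
\item\label{H2} If $z\in[y,b]$, $d(a,y)\le\rho$, and $d(y,z)\ge\rho+c_0$, then
$d(z,[a,b])\le 1/2$.
\item\label{H3} $d(z,[a,b])\le\frac12\bigl(d(z,a)+d(z,b)-d(a,b)\bigr)+\delta$.
\end{enumerate}

Let $A$ be a valence automaton over a surface group $G$. Choose points
$o_q\in\HH$, $q\in Q$, in distinct $G$-orbits. The \emph{covering graph} $\tA$
has the vertices $\gamma o_q$ with $\gamma\in G$. For each edge $(p,w,g,q)$ of $A$
and each $\gamma$, it has an edge from $\gamma o_p$ to $\gamma g o_q$. We draw
edges as geodesic segments and let $\ell\ge1$ bound their lengths. A \emph{path}
is a finite directed walk in $\tA$, and a \emph{circuit} is a closed path. A path
$\alpha$ projects to a word over $E$, whose Parikh image we denote by
$\Psi(\alpha)\in\N^E$. Two paths are \emph{parallel} if some $G$-translate of the
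first has the same initial and terminal vertex as the second.

The \emph{chord} of a path is the geodesic segment between its endpoints. The
\emph{depth} of $\alpha$ is the maximum of $d(z,\alpha')$ over all subpaths
$\alpha'$ of $\alpha$ and all points $z$ on the chord of $\alpha'$.

\section{Auxiliary Results}
We begin with what we need from \cite{BZ}. The first statement also appears in
\cite{LS}.

\begin{theorem}[Buckheister, Zetzsche]\label{thm:BZ}\leavevmode
\begin{thmlist}
\item\label{BZ:Z} If $M$ is semilinear, then so is $M\times\Z$.
\item\label{BZ:amalg} If $M_0,M_1$ are finitely generated semilinear monoids and
$F$ is a common finite subgroup containing their identities, then $M_0*_FM_1$ is
semilinear.
\item\label{BZ:neg} None of $\B\times\B$, $\B\times F_2$, $F_2\times F_2$ is
semilinear. Neither is any graph product of copies of $\B$ and $\Z$ over a path
with four vertices.
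\end{thmlist}
\end{theorem}

If $H$ has finite index in a group $G$, an automaton can keep a coset of $H$ in
its state. Hence, for every monoid $M$,
\begin{equation}\label{eq:index}
\VA(M\times G)=\VA(M\times H).
\end{equation}

The next lemma combines known results on virtual fibering with the distortion
argument used in \cite{GKS} for three-manifolds.

\begin{lemma}\label{lem:thick}
Let $M$ be a graph product, over a cycle of length $n\ge5$, of groups with at
least $n-1$ elements each. Then $M$ is not semilinear.
\end{lemma}
\begin{proof}
The kernel of $M\to\prod_vM_v$ is the fundamental group of the union, over all
edges $\{u,v\}$, of the spaces
$\Cone(M_u)\times\Cone(M_v)\times\prod_{w\ne u,v}M_w$; see \cite{PV}. This union
is functorial in the pointed sets $M_v$, and injections of pointed sets have left
inverses. Let $W$ be the graph product of copies of $\Z/(n-1)$ over the same
cycle, and let $K$ be its kernel. It follows that $K$ embeds both in $M$ and in a
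right-angled Artin group. So $K$ is torsion-free and virtually RFRS~\cite{Agol}.
It has finite index in $W$, which is hyperbolic~\cite{Meier}.

The $\ell^2$-Betti numbers of the graph product of copies of $\Z/p$ over an
$n$-cycle vanish outside degree two as soon as $p-1$ exceeds the growth rate of
the right-angled Coxeter group of the cycle~\cite{Dymara,DDJO}. This rate is the
larger root of $t^2-(n-2)t+1$, which is less than $n-2$. Thus the first
$\ell^2$-Betti number of $K$ is zero. By Kielak's theorem~\cite{Kielak}, an
infinite, finitely generated, virtually RFRS group with this property has a
subgroup $H$ of finite index and an epimorphism $\varphi\colon H\to\Z$ whose
kernel $N$ is finitely generated. Here $N\ne1$, since $H$ is not cyclic.

Choose $t$ with $\varphi(t)=1$, an element $1\ne x\in N$, and a finite symmetric
generating set $Y$ of $N$. Since $x$ lies outside the maximal cyclic subgroup
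$\langle t\rangle$, the words $t^kxt^{-k}$ label uniform quasi-geodesics. A word
over $Y$ with the same value labels a path whose distance from $t^k$ is at least
linear in $k$, as $\varphi$ shows. Its length is therefore at least exponential
in $k$~\cite[III.H.1.6]{BH}. The language
\[ \{a^kw\mid w\in Y^*,\ t^kxt^{-j}w=1\text{ for some }j\ge0\} \]
belongs to $\VA(H)$. The equation forces $j=k$, so for every $k$ the shortest
possible $w$ exists and has exponential length. In a semilinear language, it
would have length $O(k)$.
\end{proof}

In the next two lemmas, $A$ is a valence automaton over a surface group.

\begin{lemma}\label{lem:depth}\leavevmode
\begin{thmlist}
\item\label{d:many} For each $r$ there is a $c>0$ such that, for large $R$, every
path of depth at least $R$ has at least $ce^R$ non-overlapping subpaths of depth
at least $r$.
\item\label{d:short} There is a $C$ such that, for $R\ge1$, every path of depth
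at least $R+1$ has a subpath with depth in $[R,R+C]$ and chord length at most
$CR$.
\item\label{d:cf} For all $R$ and all vertices $v,w$, there is a context-free
language of projections of paths from $v$ to $w$ that includes the projections of
all such paths of depth at most $R$.
\end{thmlist}
\end{lemma}
\begin{proof}
\ref{d:many} Take a subpath that avoids $B(z,R)$ and has $z$ on its chord. Put
$\theta=2\pi e^{r-R}$. Each edge subtends an angle of at most $\ell/\sinh R$ at
$z$. After increasing $r$, this is less than $\theta$. Cut the subpath whenever
the angle between the current vertex and the previous cut reaches $\theta$. The
endpoints subtend the angle $\pi$, so we get at least $\pi/(2\theta)-1$ complete
pieces. By \ref{H1}, the chord of each passes within $R-r$ of $z$.

\ref{d:short} Let $\alpha$ be a shortest subpath of depth at least $R+1$. Its
chord has a point $z$ with $d(z,\alpha)\ge R+1$. Deleting the last edge moves the
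chord by at most $\ell$, so $\alpha$ has depth at most $R+1+\ell$. Put
$\rho=R+1+2\ell$. If the initial vertex is farther than $\rho+c_0$ from $z$, let
$y$ be the point between the two at distance $\rho+c_0$ from $z$. Some vertex of
$\alpha$ is within $\rho$ of $y$, and we discard everything before it. By
\ref{H2}, the new chord has a point within $1/2$ of $z$. Using this point, we do
the same at the other end. The resulting chord has length $O(R)$ and passes
within $1$ of $z$.

\ref{d:cf} Fix $K\ge\max\{d(v,w),2(R+\ell+\delta)\}$. The nonterminals are the
finitely many $G$-orbits $[x,y]$ of pairs of vertices with $d(x,y)\le2K$. The
rules are $[x,z]\to[x,y][y,z]$, the erasing rules for $[x,x]$, and $[x,y]\to e$
whenever $e\in E$ has a lift from $x$ to $y$. Every word derived from $[x,y]$
lifts to a path from $x$ to $y$.

Conversely, we show by induction on length that every path from $x$ to $y$ of
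depth at most $R$ with $d(x,y)\le K$ is derivable from $[x,y]$. Suppose it has at
least two edges, and cut it at all vertices within distance $K$ of $x$. These
include the second vertex, so all pieces are shorter. A piece with more than one
edge avoids $B(x,K-\ell)$, so its chord avoids $B(x,K-\ell-R)$. By \ref{H3}, this
chord has length at most $2(R+\ell+\delta)\le K$. Hence all pieces are derivable.
The cut vertices are within $2K$ of each other, so the rules combine the pieces.
\end{proof}

\begin{lemma}\label{lem:wqo}
Let $\cP$ be a set of paths of bounded depth and bounded chord length. There are
finitely many pairs $(\alpha_0,P)$, with $\alpha_0\in\cP$ and $P$ a submonoid of
$\N^E$, such that
\begin{thmlist}
\item each vector in $\Psi(\alpha_0)+P$ is the Parikh image of a path parallel to
$\alpha_0$, and
\item for each $\alpha\in\cP$, one of the pairs has $\alpha_0$ parallel to
$\alpha$ and $\Psi(\alpha)\in\Psi(\alpha_0)+P$.
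\end{thmlist}
\end{lemma}
\begin{proof}
There are finitely many classes of parallel paths in $\cP$. For each, apply
Lemma~\ref{lem:depth}\ref{d:cf} and write the Parikh image of the resulting
language as a finite union of sets $p_0+\N p_1+\dots+\N p_k$. Assign to each
$\alpha\in\cP$ one such set containing $\Psi(\alpha)$, together with coefficients
in $\N^k$. By Dickson's lemma, finitely many of the coefficient vectors assigned
within a set are minimal. Take paths $\alpha_0$ with these vectors, and
$P=\N p_1+\dots+\N p_k$.
\end{proof}

For a large integer $n$, put $m=\lceil2\log_2n\rceil$ and $J=\{m,\dots,n-m\}$. If
$\nu$ is a probability measure on $\R$, let $\nu_j$ be the measure that is uniform
on each dyadic interval of length $2^{-j}$ and gives it the same mass as $\nu$.
Translating $\nu_{j-m}$ by $s2^{-j}$ changes it by at most $2|s|2^{-m}$ in the
total variation norm.

\begin{lemma}\label{lem:entropy}
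Suppose $\nu$ is supported in $[-1,1]$ and gives mass at most $n^72^{-n}$ to each
interval of length $2^{-n}$. Then the mean of $\|\nu_{j+m}-\nu_{j-m}\|$ over
$j\in J$ is $O(n^{-1/2}\log n)$.
\end{lemma}
\begin{proof}
Let $I_j=\int\log(d\nu_j/dx)\,d\nu_j$. For $j\le k$, the difference $I_k-I_j$ is
the relative entropy of $\nu_k$ with respect to $\nu_j$, so it is nonnegative.
Since $I_0\ge-\log3$ and $I_n\le7\log n$, the sum of $I_{j+m}-I_{j-m}$ over $J$ is
$O(m\log n)$. Pinsker's inequality gives
$\|\nu_{j+m}-\nu_{j-m}\|^2\le2(I_{j+m}-I_{j-m})$, and the Cauchy--Schwarz
inequality finishes the proof.
\end{proof}

\section{Surface Groups}
Throughout this section, $A$ is a valence automaton over a surface group $G$. We
first show that a strongly connected automaton has very deep paths only if all
its moves can be undone. We then show that such paths are never needed to attain
a Parikh image. Both steps use one averaging argument.

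\subsection{Winding}
A strongly connected automaton $A$ is \emph{full} if every edge of $\tA$ lies on
a circuit and the stabilizers of the components of $\tA$ have finite index in $G$.

\begin{lemma}\label{lem:winding}
Suppose $A$ is strongly connected and not full. There are $r_0$ and $K$ such
that, for every $z\in\HH$, every path avoiding $B(z,r_0)$ sweeps an angle of
absolute value at most $K$ around $z$.
\end{lemma}
\begin{proof}
Let $\Fut(v)\subseteq\HH$ be the union of all paths starting at $v$. We use the
following observation.
\begin{itemize}
\item[$(*)$] If some bounded set can be reached from every vertex in $\Fut(v)$,
then every edge of $\tA$ lies on a circuit.
\end{itemize}
Indeed, fix an edge of $A$. Starting at $v$, repeatedly traverse a lift of this
edge and then move to the bounded set. Some vertex of that set is visited twice.

\emph{Circuits.} Let $X$ be a strongly connected component of $\tA$ and $H$ its
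stabilizer. Then $X/H$ is finite, so $H$ is finitely generated. Every vertex can
reach a translate of $X$. If $H$ had finite index, there would be finitely many
translates, and $A$ would be full by $(*)$. So $H$ has infinite index. As it
contains no parabolic elements, it is convex cocompact, but not cocompact
(see~\cite{Katok}). Hence $X$ lies in an $H$-invariant closed convex set
$Y\ne\HH$ with compact quotient. Such a set misses a half-plane and contains no
disc of some radius $r_0$. There are finitely many orbits of components, so one
$r_0$ serves for all. A circuit that avoids $B(z,r_0)$ and winds around $z$ would
have $B(z,r_0)$ in its convex hull. Therefore, circuits avoiding $B(z,r_0)$ sweep
the angle $0$.

\emph{A half-plane.} We claim that some $\Fut(v)$ misses a half-plane. If all
edges lie on circuits, we have just seen this. Otherwise, by $(*)$, for every $k$
some vertex cannot reach $B(i,k)$. Among the vertices it can reach, let $w_k$ be
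closest to $i$. Then $\Fut(w_k)$ has no vertex in the disc $B(i,d(i,w_k))$. Along
a subsequence, we can translate all $w_k$ to one vertex $v$ so that these discs
converge to a horoball. Thus $\Fut(v)$ misses a horoball, centered at some $\xi$.

Suppose $v$ can reach a vertex $\gamma v$ with $\gamma\xi\ne\xi$. Then
$\Fut(\gamma v)$ misses horoballs at both $\xi$ and $\gamma\xi$, so it meets the
line joining them in a bounded set. By $(*)$, some vertex $v'$ in $\Fut(\gamma v)$
cannot reach the $\ell$-neighborhood of this set. So $\Fut(v')$ stays on one side
of the line. If there is no such $\gamma$, then $\Fut(v)$ stays within bounded
distance of an orbit of the stabilizer of $\xi$. This stabilizer is trivial or
generated by a hyperbolic element, and the claim follows again.

Every state occurs in every set $\Fut(v)$. So there is a $C$ such that, for each
$v$, the set $\Fut(v)$ misses a half-plane containing a point within $C$ of $v$.
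Reversing all edges gives the same for paths that end at $v$.

\emph{The bound.} Consider a path avoiding $B(z,r_0)$. After deleting circuits,
which does not change the angle, it visits no vertex twice. Let $v$ be its vertex
closest to $z$. By symmetry, it suffices to treat the part after $v$. This part
misses a half-plane containing a point $y$ with $d(v,y)\le C$. Let $\sigma$
consist of $[z,y]$ followed by a ray from $y$ inside the half-plane that does not
return to $z$. The path keeps distance at least $d(z,v)-\ell$ from $z$, so it can
meet $\sigma$ only within $C+\ell$ of $y$. Hence boundedly many of its edges meet
$\sigma$, and each sweeps less than $\pi$. Since $\sigma$ joins $z$ to infinity
and itself sweeps at most $\pi$, each stretch avoiding $\sigma$ sweeps at most
$3\pi$.
\end{proof}

\subsection{Averaging along deep paths}\label{sec:avg}
In this subsection we are given the following data:
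\begin{itemize}
\item a sequence of paths whose depths tend to infinity, and a number $r>\ell$;
\item for each vertex $v$, an $L$-Lipschitz function $\beta_v\colon\HH\to\R$, such
that $\beta_{\gamma v}=\beta_v\circ\gamma^{-1}$ for $\gamma\in G$;
\item for each of the paths $v_0,v_1,\dots$, real numbers $\eta_t$ with
$|\eta_t-\eta_{t'}|\le L\,d(v_t,v_{t'})$.
\end{itemize}
We suppress the index of the path. Limits and the symbols $O$ and $o$ refer to
this index, and we pass to subsequences freely.

\emph{Coordinates.} A path of depth $R$ has a portion that makes a half turn
around some point $z$, stays outside $B(z,R)$, and stays on one side of a line
through $z$. Conjugating $G$ by a reflection if necessary, we may assume that all
these turns are counterclockwise. Choose $\iota\in\GG$ that maps $3i$ to $z$ and
$\{|w|\le3\}$ to the side in question. We measure real and imaginary parts after
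applying $\iota^{-1}$. Passing to a subpath $v_0,\dots,v_N$, we then have
$\re v_0<-1$, $\re v_N>2$, and $\max_t\im v_t\to0$.

For $x\in[0,1]$, let $t(x)$ be the least $t$ with
$\re v_t+\sinh(r)\im v_t\ge x$, and put $v(x)=v_{t(x)}$. The function $t$ is
nondecreasing. The vertex $v(x)$ is within distance $r$ of the vertical line
through $x$. Up to $v(x)$, the path stays to the left of this line, at distance
more than $r-\ell$.

There is an $n$ such that the set of $x$ with $2^{-n-1}<\im v(x)\le2^{-n}$ has
Lebesgue measure at least $n^{-2}$, and $n\to\infty$. Let $m$ and $J$ be as in
Lemma~\ref{lem:entropy}. Define elements of $\GG$ by
\[ g_{x,j}(z)=\iota(x+2^{-j}z),\qquad a(z)=2z,\qquad
   h_s(z)=\frac{z}{sz+1},\qquad \tau(z)=z+1. \]
Write $v(x)=\gamma_xo_{q(x)}$. For $x$ in the set just chosen, the element
$\gamma_x^{-1}g_{x,n}$ lies in a fixed compact subset of $\GG$, which is covered
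by $O(n^3)$ balls of radius $1/n$. Hence this set has a compact subset $S$ of
measure at least $n^{-6}$ on which $q(x)=q$ is constant and
\[ \gamma_x^{-1}g_{x,n}=c\,h_{\theta(x)}b_x. \]
Here $c\in\GG$ does not depend on $x$, we have $|\theta(x)|<1$, and the $b_x$ are
affine maps that tend to the identity uniformly. Let $\mu$ be normalized Lebesgue
measure on $S$. It satisfies the hypothesis of Lemma~\ref{lem:entropy}.

\emph{A limit measure.} The $L$-Lipschitz functions on $\HH$, taken modulo
constants, form a compact space under locally uniform convergence. Let $\cH$ be
the closure of the set of all $\beta_v$ in this space. Let $\Omega$ be the compact
space of pairs $(Gg,\beta\circ g)$ with $g\in\GG$ and $\beta\in\cH$. It is the
quotient of $\GG\times\cH$ by the diagonal action of $G$. The group $\GG$ acts on
it continuously from the right. Put $\omega(g,v)=(Gg,\beta_v\circ g)$, so that
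\[ \omega(\gamma g,\gamma v)=\omega(g,v),\qquad \omega(g,v)h=\omega(gh,v)
   \qquad(\gamma\in G,\ h\in\GG). \]
Draw $j$ uniformly from $J$ and, independently, $x$ from $\mu$. We may assume that
the law of $\omega(g_{x,j},v(x))$ converges weakly to a probability measure $\Pi$
on $\Omega$.

\begin{lemma}\label{lem:horo}
The measure $\Pi$ is invariant under every $h_s$.
\end{lemma}
\begin{proof}
Put $k=n-j$, which is also uniform in $J$. We have
\[ \gamma_x^{-1}g_{x,j}=c\,h_{\theta(x)}a^k\cdot(a^{-k}b_xa^k),
   \qquad h_\theta a^kh_s=h_{\theta+s2^{-k}}\,a^k, \]
and $a^{-k}b_xa^k$ tends to the identity uniformly in $k\ge0$.

Let $\nu$ be the law of $\theta(x)$. Suppose $|\theta(x)-\theta(x')|\le2^{-n}$.
By the formulas with $k=n$, the elements $\gamma_x^{-1}g_{x,0}$ and
$\gamma_{x'}^{-1}g_{x',0}$ differ by a bounded right factor. So
$\gamma_x^{-1}\iota(i)$ and $\gamma_{x'}^{-1}\iota(i)$ are at bounded distance. As
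$G$ is discrete and cocompact, this leaves $O(1)$ possibilities for $\gamma_{x'}$
once $x$ is given. Each possibility confines $x'$ to an interval of length
$O(2^{-n})$. Thus $\nu$ gives mass $O(n^62^{-n})$ to intervals of length $2^{-n}$,
and Lemma~\ref{lem:entropy} applies to $\nu$.

Let $\psi$ be continuous on $\Omega$ and put
$\psi_k(\theta)=\psi(\omega(ch_\theta a^k,o_q))$. By uniform continuity,
$\int\psi(\omega)\,d\Pi$ and $\int\psi(\omega h_s)\,d\Pi$ are the limits of the
means over $k\in J$ of
\[ \int\psi_k(\theta)\,d\nu\qquad\text{and}\qquad\int\psi_k(\theta+s2^{-k})\,d\nu. \]
Both integrands vary by $o(1)$ on intervals of length $2^{-k-m}$. So we may
replace $\nu$ by $\nu_{k+m}$ and then, by Lemma~\ref{lem:entropy}, by $\nu_{k-m}$.
Translation by $s2^{-k}$ changes the last measure by $o(1)$.
\end{proof}

\emph{Neighboring vertices.} For $j\in J$, define the nondecreasing map
$T\colon\R\to S$ by
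\[ Tx=\min\{y\in S\mid\mu((-\infty,y])\ge\mu_{j+m}((-\infty,x])\}. \]
It sends $\mu_{j+m}$ to $\mu$, and $|Tx-x|\le2^{-j-m}$ holds
$\mu_{j+m}$-almost everywhere. Now draw $j$ uniformly from $J$, draw $x$ from
$\mu_{j-m}$, and put
\[ x'=x+2^{-j},\qquad g=g_{x,j},\qquad v=v(Tx),\qquad v'=v(Tx'). \]
Then $g_{x',j}=g\tau$, and $v$ occurs no later than $v'$ on the path. For
$w\in\HH$, let
\[ \Delta(w)=\bigl(\beta_v(gw)-\eta_{t(Tx)}\bigr)
            -\bigl(\beta_{v'}(gw)-\eta_{t(Tx')}\bigr). \]

\begin{lemma}\label{lem:drop}\leavevmode
\begin{thmlist}
\item\label{dr:near} With probability tending to $1$, both $|Tx-x|$ and
$|Tx'-x'|$ are at most $2^{-j-m}$.
\item\label{dr:law} The laws of $\omega(g,v)$ and of $\omega(g\tau,v')$ converge
to $\Pi$.
\item\label{dr:mean} For each $w\in\HH$, the expectation of
$\Delta(w)+\Delta(1-\bar w)$ tends to $0$.
\end{thmlist}
\end{lemma}
\begin{proof}
Given $j$, the laws of $x$ and $x'$ differ by at most $2^{1-m}$. By
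Lemma~\ref{lem:entropy}, both are within $o(1)$ of $\mu_{j+m}$ on average over $j$.
This gives \ref{dr:near}. It also gives \ref{dr:law}, because $g_{x,j}$ and
$g_{Tx,j}$ differ by a right factor $z\mapsto z+O(2^{-m})$ when
$|Tx-x|\le2^{-j-m}$.

For \ref{dr:mean}, put $Z_j(x)=\beta_{v(Tx)}(g_{x,j}(w-1))-\eta_{t(Tx)}$. Then
\[ \Delta(w)=\bigl(\beta_v(gw)-\beta_v(g(w-1))\bigr)+\bigl(Z_j(x)-Z_j(x')\bigr). \]
The vertices and points involved are within $O(n)$ of $\iota(i)$, and
$\beta_v(v)=O(1)$. So $Z_j$ varies by $O(n)$ on $[0,2]$, and the second term has
expectation $O(n2^{-m})=o(1)$. Write $\beta$ for the second coordinate of a point
of $\Omega$. By \ref{dr:law}, the expectation of $\Delta(w)+\Delta(1-\bar w)$
tends to
\[ \int\bigl(\beta(w)-\beta(-\bar w)\bigr)\,d\Pi
  -\int\bigl(\beta(w-1)-\beta(1-\bar w)\bigr)\,d\Pi. \]
Both integrals have the form $I=\int(\beta(z)-\beta(-\bar z))\,d\Pi$. There is an
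$s$ with $-\bar z=h_sz$. By Lemma~\ref{lem:horo}, we have
$kI=\int(\beta(z)-\beta(h_{ks}z))\,d\Pi$ for all $k\in\N$. The right-hand side is
at most $L\,d(z,h_{ks}z)=O(\log k)$ in absolute value, so $I=0$.
\end{proof}

We apply this twice. The first application uses a bounded function that would
have to decrease along deep paths.

\begin{lemma}\label{lem:full}
If $A$ is strongly connected and has paths of unbounded depth, then $A$ is full.
\end{lemma}
\begin{proof}
Suppose not. Fix paths of increasing depth, oriented as in
Section~\ref{sec:avg}, and let $r_0$ and $K\ge1$ be as in Lemma~\ref{lem:winding}.
Let $\Phi(v,z)\in[0,K]$ be the supremum of $0$ and of the angles swept around $z$
by paths that start at $v$ and avoid $B(z,r_0)$. Put
\[ \beta_v(z)=\inf_{y\in\HH}\bigl(\Phi(v,y)+10K\,d(z,y)\bigr). \]
These functions are equivariant, $10K$-Lipschitz, and take values in $[0,K]$. Only
points $y$ with $d(z,y)\le1/10$ matter for the infimum. We use
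Section~\ref{sec:avg} with $\eta_t=0$ and $r=r_0+\ell+1$.

Let $w=\frac12+i$, and consider the event in Lemma~\ref{lem:drop}\ref{dr:near}. We
apply $g^{-1}$ to the picture. Since $j\le n-m$, the vertices $v$ and $v'$ are
then at Euclidean distance $o(1)$ from $0$ and $1$, respectively. The subpath from
$v$ to $v'$ stays at distance more than $r_0+1$ from a vertical line through
$1+o(1)$. If $d(w,y)\le1/10$, then $y$ and the vertical ray above $y$ are within
distance $1$ of that line. So the subpath avoids both $B(y,r_0)$ and this ray. It
therefore sweeps the angle that $[0,1]$ subtends at $y$, up to $o(1)$, and this is
more than $1$. Hence $\Phi(v,gy)\ge\Phi(v',gy)+1$ for all these $y$, which gives
$\Delta(w)\ge1$.

Thus $\Delta(w)\ge1$ with probability tending to $1$, and $|\Delta(w)|\le K$
always. Since $w=1-\bar w$, this contradicts Lemma~\ref{lem:drop}\ref{dr:mean}.
\end{proof}

For $f\in\R^E$ and a path $\alpha$, put $f(\alpha)=\langle f,\Psi(\alpha)\rangle$.
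We call $\alpha$ \emph{$f$-minimal} if no parallel path has a smaller value. This
property passes to subpaths. If $\tA$ is strongly connected, then every edge can
be undone by a path of bounded length. By the \v{S}varc--Milnor lemma, any
vertices $u,v$ are then joined by a path with $O(d(u,v))$ edges.

\begin{lemma}\label{lem:gauge}
Suppose $\tA$ is strongly connected and there are $f$-minimal paths of unbounded
depth. Then there are $f'\in\R_{\ge0}^E$ and a real function $b$ on the vertices
such that $f'(e)=f(e)+b(u')-b(u)$ for every edge $e$ from $u$ to $u'$.
\end{lemma}
\begin{proof}
Since a minimal path exists, $f$ is nonnegative on circuits. Let $D(u,v)$ be the
infimum of $f$ over all paths from $u$ to $v$. Then $D$ satisfies the triangle
inequality, and $-D(v,u)\le D(u,v)\le L\,d(u,v)$ for some $L$. Put
\[ \beta_v(z)=\inf_u\bigl(D(u,v)+L\,d(z,u)\bigr), \]
where $u$ ranges over the vertices. This is an $L$-Lipschitz extension of
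$D(\cdot,v)$. On an $f$-minimal path $v_0,v_1,\dots$, let $\eta_t=D(v_0,v_t)$. For
$t\le t'$, we have $\eta_{t'}-\eta_t=D(v_t,v_{t'})$, and hence
$\beta_{v_{t'}}-\eta_{t'}\le\beta_{v_t}-\eta_t$.

We use Section~\ref{sec:avg} with these data and any $r>\ell$. The last inequality
says that $\Delta\ge0$. By Lemma~\ref{lem:drop}\ref{dr:mean}, $\Delta(w)\to0$ in
probability for every $w$. As $\Delta$ is $2L$-Lipschitz, the convergence is
locally uniform. So the distance between $\omega(g,v)\tau$ and $\omega(g\tau,v')$
tends to $0$ in probability. By Lemma~\ref{lem:drop}\ref{dr:law}, $\Pi$ is
invariant under $\tau$. Since $\tau$ and the $h_s$ generate $\GG$, it is invariant
under $\GG$.

The lift of $\Pi$ to $\GG\times\cH$ is thus invariant under right translations of
the first factor. So it is the product of a Haar measure and a probability measure
$\sigma$ on $\cH$. The lift is also invariant under the diagonal action of $G$,
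and $\GG$ is unimodular. Hence $\sigma$ is $G$-invariant. Fix a vertex $u_0$ and
put $b(u)=\int(\beta(u)-\beta(u_0))\,d\sigma(\beta)$. For an edge $e$ from $u$ to
$u'$, the number $f(e)+b(u')-b(u)$ depends only on the orbit of $e$. It is
nonnegative, because $\beta(u)\le f(e)+\beta(u')$ holds for every $\beta_v$ and
therefore on $\cH$.
\end{proof}

\subsection{Parikh images}
We call a path $\alpha$ \emph{reducible} if there are $k\ge1$, paths
$\alpha_1,\dots,\alpha_k$ parallel to $\alpha$, and a nonempty circuit $\lambda$
sharing a state with $\alpha$ such that
\begin{equation}\label{eq:red}
k\Psi(\alpha)=\Psi(\alpha_1)+\dots+\Psi(\alpha_k)+\Psi(\lambda).
\end{equation}
Subpaths of irreducible paths are irreducible.

\begin{lemma}\label{lem:irred}
The irreducible paths have bounded depth.
\end{lemma}
\begin{proof}
Let $A$ be a counterexample with the fewest edges and no isolated states. An
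irreducible path that does not use $e\in E$ remains irreducible when $e$ is
deleted. So there is an $r$ such that every irreducible path of depth at least $r$
uses every edge of $A$. By Lemma~\ref{lem:depth}\ref{d:many}, some path has two
non-overlapping subpaths of this kind, so $A$ is strongly connected. By
Lemma~\ref{lem:full}, it is full. We replace $\tA$ by one of its components and
$G$ by the stabilizer, which is again a surface group. This affects neither
parallelism nor reducibility. Now $\tA$ is strongly connected.

Let $U\subseteq\R^E$ be the span of the Parikh images of circuits. For a path
$\alpha$, let $W$ be the convex hull of the Parikh images of the paths parallel to
$\alpha$. By strong connectivity, the affine hull of $W$ is $\Psi(\alpha)+U$.
Suppose $\Psi(\alpha)$ is in the relative interior of $W$, and let $\lambda$ be a
nonempty circuit through the initial vertex of $\alpha$. Then
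$\Psi(\alpha)-\Psi(\lambda)/k\in W$ for large $k$. This rational point is a
rational convex combination of Parikh images. Clearing denominators gives
\eqref{eq:red} with a power of $\lambda$. Consequently, if $\alpha$ is
irreducible, then $W$ has a supporting hyperplane at $\Psi(\alpha)$, that is,
$\alpha$ is $f$-minimal for some unit vector $f\in U$.

Choose irreducible $f_k$-minimal paths whose depths tend to infinity, such that
the unit vectors $f_k\in U$ converge to some $f$. We claim that for every $R\ge1$
there is an irreducible $f$-minimal path of depth at least $R$ and chord length at
most $CR$, with $C$ as in Lemma~\ref{lem:depth}\ref{d:short}. Apply
Lemma~\ref{lem:wqo} to the set $\cP$ of irreducible paths with depth in $[R,R+C]$
and chord length at most $CR$. For large $k$, the $k$-th path has a subpath
$\alpha^{(k)}\in\cP$. For infinitely many $k$, the same pair $(\alpha_0,P)$ is
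assigned to it, say $\Psi(\alpha^{(k)})=\Psi(\alpha_0)+p_k$ with $p_k\in P$. Some
parallel path has Parikh image $\Psi(\alpha_0)+2p_k$, so minimality gives
$\langle f_k,p_k\rangle\ge0$. Hence $\alpha_0$ is $f_k$-minimal for these $k$, and
therefore $f$-minimal. This proves the claim.

Let $f'\ge0$ be as in Lemma~\ref{lem:gauge}. It has the same minimal paths as $f$
and agrees with $f$ on circuits. Since $0\ne f\in U$, there is an edge $e$ with
$f'(e)>0$. The path from the claim is parallel to one with $O(R)$ edges, so its
$f'$-value is $O(R)$. By Lemma~\ref{lem:depth}\ref{d:many}, it also has $ce^R$
non-overlapping subpaths of depth at least $r$, each of which uses $e$. This is
impossible for large $R$.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:surface}
Every surface group is semilinear.
\end{theorem}
\begin{proof}
We may assume that $A$ has a single final state $q_f$. Call a path from $o_{q_0}$
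to $o_{q_f}$ a \emph{run}. The Parikh image of the accepted language is a linear
image of the set of Parikh images of runs. So it suffices to show that the latter
is semilinear.

By Lemma~\ref{lem:irred}, there is an $R\ge1$ such that all paths of depth at
least $R$ are reducible. Apply Lemma~\ref{lem:wqo} to the set $\cP$ of paths with
depth in $[R,R+C]$ and chord length at most $CR$. For each of the finitely many
resulting paths $\alpha_0$, fix a relation \eqref{eq:red}. For $S\subseteq Q$, let
$N_S$ be the monoid generated by the vectors $\Psi(\lambda)$ of those circuits in
these relations that visit a state in $S$.

Let $\rho$ be a run and $S$ its set of states. Let $\rho'$ be a shortest run with
state set $S$ such that $\Psi(\rho)\in\Psi(\rho')+N_S$. We claim that the depth of
$\rho'$ is at most some $R'$ that depends only on $A$.

Mark one visit of $\rho'$ to each state in $S$. If the depth is large enough,
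Lemma~\ref{lem:depth}\ref{d:many} and \ref{d:short} provide as many
non-overlapping subpaths in $\cP$ as we wish. At most $|Q|$ of them have a marked
visit in their interior. Among the others, we find $k+1$ that are assigned the
same pair $(\alpha_0,P)$, where $k$ is the number in the relation fixed for
$\alpha_0$. Their Parikh images are $\Psi(\alpha_0)+p_i$ with
$p_0,\dots,p_k\in P$. Replace $k$ of them by $\alpha_1,\dots,\alpha_k$. Replace
the last one by a parallel path with Parikh image
$\Psi(\alpha_0)+p_0+\dots+p_k$.

The result is a run with Parikh image $\Psi(\rho')-\Psi(\lambda)$. It uses no new
edges and retains the marked visits, so its state set is $S$. Moreover,
$\Psi(\lambda)\le\Psi(\rho')$, so $\Psi(\lambda)\in N_S$. This contradicts the
choice of $\rho'$ and proves the claim.

Take the context-free language of Lemma~\ref{lem:depth}\ref{d:cf} for $R'$,
$o_{q_0}$, and $o_{q_f}$. Let $L_S$ be its intersection with the regular set of
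walks from $q_0$ whose state set is $S$. We have shown that the Parikh image of
every run lies in
\[ \bigcup_{S\subseteq Q}\bigl(\Psi(L_S)+N_S\bigr). \]
Conversely, every vector in this set belongs to a run, since the circuits that
generate $N_S$ can be inserted into any run with state set $S$. The set is
semilinear by Parikh's theorem.
\end{proof}

Together with \eqref{eq:index} and Theorem~\ref{thm:BZ}\ref{BZ:Z}, this yields the
following.

\begin{corollary}\label{cor:polygon}
If a group has a subgroup of finite index of the form $G\times\Z^k$, where $G$ is
a surface group and $k\ge0$, then it is semilinear. In particular, every graph
product of groups of order two over a cycle of length $n\ge4$ is semilinear.
\end{corollary}
\begin{proof}
For $n\ge5$, this graph product is the reflection group of a right-angled
hyperbolic $n$-gon. For $n=4$, it is virtually $\Z^2$.
\end{proof}

Our proof does not compute the semilinear sets. Nevertheless, it yields a decision
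procedure. A subset of $G$ is \emph{rational} if it is the image of a regular
language over a generating set.

\begin{corollary}\label{cor:rational}
Let $G$ be a surface group with a finite symmetric generating set $X$. For every
rational $K\subseteq G$, the geodesic words over $X$ that represent elements of
$K$ form a regular language. The rational subsets of $G$ form a Boolean algebra.
Given $g\in G$ and an automaton for $K$, it is decidable whether $g\in K$.
\end{corollary}
\begin{proof}
Choose $A$ so that $g\in K$ if and only if $go_{q_f}$ is reachable from $o_{q_0}$.
Comparing lengths in \eqref{eq:red} shows that shortest paths are irreducible. So
their depth is at most some $R$.

Let $x_1\cdots x_N$ be a geodesic word for $g\in K$, and let $\alpha$ be a
shortest path from $o_{q_0}$ to $go_{q_f}$. Put $\rho=R+\ell+1$ and mark points on
the chord of $\alpha$ at intervals of $\rho+c_0$. Suppose a vertex of $\alpha$ is
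within $\rho$ of one marked point. By \ref{H2}, the chord of the rest of $\alpha$
passes within $1/2$ of the next. So the rest of $\alpha$ has a vertex within
$\rho$ of the next marked point. By induction and the stability of
quasi-geodesics, $\alpha$ has vertices $v_0=o_{q_0},v_1,\dots,v_N$, in this order
and possibly repeated, with $d(v_i,x_1\cdots x_io_{q_0})\le R'$. Here $R'$ does
not depend on the word.

Consider the finite automaton whose states are the vertices within $R'$ of
$o_{q_0}$. It starts in $o_{q_0}$, can move from $u$ to $u'$ on the letter $x$ if
$xu'$ is reachable from $u$, and accepts in $u$ if $o_{q_f}$ is reachable from
$u$. It accepts only words for elements of $K$, and it accepts all geodesic ones.
In a hyperbolic group, the set of all geodesic words is regular and is the
language of an automatic structure~\cite{Epstein}. This proves the first two
statements.

To decide membership, search in parallel for a path from $o_{q_0}$ to $go_{q_f}$
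and for regular languages $L_q$, $q\in Q$, of geodesic words such that
\begin{itemize}
\item $L_{q_0}$ contains the empty word,
\item if an edge from $p$ to $q$ has label $h$, then for all $w\in L_p$, every
geodesic word for $wh$ lies in $L_q$, and
\item no word in $L_{q_f}$ represents $g$.
\end{itemize}
These conditions can be checked with the automatic structure, and they imply
$g\notin K$. If $g\notin K$, such languages exist: apply the first statement to
the set of labels of walks from $q_0$ to $q$. So one of the two searches halts.
\end{proof}

\section{Graph Products}
In this section, each vertex of $\Gamma$ carries $\B$, $\Z$, or a nontrivial
finite group, and $M$ is the graph product. A hole of length $n$ is \emph{thick}
if each of its vertices carries a monoid with at least $n-1$ elements. A hole $C$
is \emph{thin} if all its vertices carry groups of order two and, for every
connected component of $\Gamma\setminus C$, the neighbors of this component in
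$C$ form a clique. The empty set counts as a clique.

\begin{theorem}\label{thm:main}
Suppose every hole of $\Gamma$ is thick or thin. Then $M$ is semilinear if and
only if
\begin{thmlist}
\item\label{c:hole} no hole is thick,
\item\label{c:B} whenever $v$ carries $\B$, no vertex of $N(v)$ carries $\B$, and
$N(v)$ contains at most one pair of non-adjacent vertices, both of which must
carry groups of order two, and
\item\label{c:path} there is no induced path with four vertices whose two inner
vertices carry $\Z$.
\end{thmlist}
\end{theorem}
\begin{proof}
Suppose $M$ is semilinear. We use Theorem~\ref{thm:BZ}\ref{BZ:neg} and the fact
that a free product of two nontrivial groups contains $F_2$ unless both have order
two.

Let $v$ carry $\B$. Then no neighbor carries $\B$, and $M_{N(v)}$ is a group that
does not contain $F_2$. So non-adjacent vertices in $N(v)$ carry groups of order
two, and no vertex of $N(v)$ belongs to two non-adjacent pairs. Two disjoint
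non-adjacent pairs would thus form a hole of length four inside $N(v)$. This hole
would be neither thick nor thin. This proves \ref{c:B}.

By \ref{c:B}, the vertices of a thick hole carry groups. If its length is four,
$M$ contains $F_2\times F_2$. Greater lengths are excluded by
Lemma~\ref{lem:thick}. This proves \ref{c:hole}.

Suppose $a,b,c,d$ is an induced path in which $b$ and $c$ carry $\Z$. If $M_a$ is
finite, let $\Gamma'$ consist of $|M_a|$ copies of the path $b,c,d$, glued at $b$.
The group $M_a$ permutes the copies regularly. Comparing presentations shows that
$M_{\{a,b,c,d\}}$ is the semidirect product of the graph product over $\Gamma'$
with $M_a$. Moreover, $\Gamma'$ has an induced path $c',b,c,d$, where $c'$ is
another copy of $c$. So we may assume that $a$ carries $\B$ or $\Z$, and likewise
$d$. This contradicts Theorem~\ref{thm:BZ}\ref{BZ:neg} and proves \ref{c:path}.

For the converse, we use induction on $|V|$. The hypothesis and the three
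conditions pass to induced subgraphs. Call a clique \emph{finite} if all its
vertices carry finite groups. If removing a finite clique $S$ leaves a
disconnected graph, then $M=M_{V_0}*_{M_S}M_{V_1}$ for proper subsets $V_0,V_1$ of
$V$, and $M_S$ is a finite group. In this case, $M$ is semilinear by
Theorem~\ref{thm:BZ}\ref{BZ:amalg}. So assume that no finite clique separates
$\Gamma$. Any hole is thin and must then be all of $\Gamma$, in which case
Corollary~\ref{cor:polygon} applies. We may therefore assume that $\Gamma$ is
chordal.

Choose a vertex $b$ as follows. If some vertex carries $\Z$, let $b$ be one for
which $N[b]$ is maximal under inclusion among such vertices. Otherwise, let $b$
carry $\B$ if possible. Failing that, let $b$ be arbitrary. We claim that
$N[b]=V$.

If not, let $X$ be a component of $\Gamma\setminus N[b]$, and let
$S\subseteq N(b)$ be the set of its neighbors outside $X$. Two non-adjacent
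vertices of $S$ would form a hole together with $b$ and a shortest connection
through $X$. So $S$ is a clique. It separates $X$ from $b$, so it contains a
vertex $c$ with $M_c$ infinite. By the choice of $b$, the monoid $M_b$ is infinite
too. Let $d\in X$ be adjacent to $c$. Since $b$ and $d$ are non-adjacent neighbors
of $c$, condition \ref{c:B} shows that $c$ carries $\Z$. Hence so does $b$. As
$d\in N[c]\setminus N[b]$, maximality provides a vertex $a\in N[b]\setminus N[c]$.
Then $a,b,c,d$ is a hole or violates \ref{c:path}. This proves the claim.

Thus $M=M_b\times M_{V\setminus\{b\}}$. If $M_b$ is finite or $\Z$, we conclude by
induction, using \eqref{eq:index} or Theorem~\ref{thm:BZ}\ref{BZ:Z}. If $M_b=\B$,
then no vertex carries $\Z$. By \ref{c:B}, the group $M_{V\setminus\{b\}}$ is
either finite or the direct product of a finite group and the infinite dihedral
group. So $\VA(M)\subseteq\VA(\B\times\Z)$ by \eqref{eq:index}. The languages in
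$\VA(\B)$ are context-free, so $M$ is semilinear by
Theorem~\ref{thm:BZ}\ref{BZ:Z}.
\end{proof}

If all finite groups are large, then every hole is thick and the statement becomes
simpler. Without any finite groups, the following is the characterization of
Buckheister and Zetzsche.

\begin{corollary}
Suppose each finite vertex group has at least $\max\{3,|V|-1\}$ elements. Then $M$
is semilinear if and only if
\begin{thmlist}
\item $\Gamma$ is chordal,
\item the neighbors of each vertex carrying $\B$ form a clique and carry groups,
and
\item there is no induced path with four vertices whose two inner vertices carry
$\Z$.
\end{thmlist}
\end{corollary}

\begin{thebibliography}{99}
\bibitem{Agol} I.~Agol, Criteria for virtual fibering, \emph{J. Topol.} 1 (2008),
269--284.

\bibitem{ABDFR} L.~Asencio-Mart\'in, J.~R. Britnell, A.~Duncan, D.~Francoeur, and
S.~Rees, Stallings foldings for rational subsets of automatic groups,
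arXiv:2607.26284, 2026.

\bibitem{Benois} M.~Benois, Parties rationnelles du groupe libre, \emph{C. R.
Acad. Sci. Paris S\'er. A} 269 (1969), 1188--1190.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive
Curvature}, Springer, 1999.

\bibitem{BZ} P.~Buckheister and G.~Zetzsche, Semilinearity and context-freeness of
languages accepted by valence automata, \emph{Proc. MFCS 2013}; arXiv:1306.3260.

\bibitem{DDJO} M.~W. Davis, J.~Dymara, T.~Januszkiewicz, and B.~Okun, Weighted
$L^2$-cohomology of Coxeter groups, \emph{Geom. Topol.} 11 (2007), 47--138.

\bibitem{Dymara} J.~Dymara, Thin buildings, \emph{Geom. Topol.} 10 (2006),
667--694.

\bibitem{Epstein} D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S.
Paterson, and W.~P. Thurston, \emph{Word Processing in Groups}, Jones and
Bartlett, 1992.

\bibitem{FG} I.~Foniqi and R.~D. Gray, Magnus submonoids and membership problems
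in one-relator, surface and hyperbolic groups, preprint.

\bibitem{GKS} R.~H. Gilman, R.~P. Kropholler, and S.~Schleimer, Groups whose word
problems are not semilinear, \emph{Groups Complex. Cryptol.} 10 (2018), 53--62.

\bibitem{HS} M.~Hochman and P.~Shmerkin, Local entropy averages and projections of
fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{JS} M.~Jacques and I.~Short, Semigroups of isometries of the hyperbolic
plane, arXiv:1609.00576.

\bibitem{Katok} S.~Katok, \emph{Fuchsian Groups}, University of Chicago Press,
1992.

\bibitem{Kielak} D.~Kielak, Residually finite rationally solvable groups and
virtual fibring, \emph{J. Amer. Math. Soc.} 33 (2020), 451--486.

\bibitem{LS} M.~Lohrey and B.~Steinberg, The submonoid and rational subset
membership problems for graph groups, \emph{J. Algebra} 320 (2008), 728--755.

\bibitem{MT} G.~A. Margulis and G.~M. Tomanov, Invariant measures for actions of
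unipotent groups over local fields on homogeneous spaces, \emph{Invent. Math.} 116
(1994), 347--392.

\bibitem{Meier} J.~Meier, When is the graph product of hyperbolic groups
hyperbolic?, \emph{Geom. Dedicata} 61 (1996), 29--41.

\bibitem{PV} T.~E. Panov and Ya.~A. Veryovkin, Polyhedral products and commutator
subgroups of right-angled Artin and Coxeter groups, \emph{Sb. Math.} 207 (2016),
1582--1600.

\bibitem{Parikh} R.~J. Parikh, On context-free languages, \emph{J. ACM} 13 (1966),
570--581.
\end{thebibliography}

\end{document}
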